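# Connectivity of Arbitrary Uncertainty Regions and Steiner Trees with Many Budgets

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Best-Case Connectivity with Uncertainty (BCU), one point is chosen from each of $n$ regions so as to minimize the longest edge of a spanning tree. Earlier approximation algorithms apply to special regions, such as point pairs and disjoint unit disks. We give a randomized polynomial-time algorithm with a polylogarithmic ratio for arbitrary regions, in any fixed dimension and in any finite metric space. A polylogarithmic loss is unavoidable even in the plane, and no constant factor is possible even for points and vertical unit segments, under standard complexity assumptions.

The algorithm rests on a general theorem of network design. In an undirected graph with any number of cost functions, the Steiner tree, group Steiner tree or Steiner forest that minimizes the largest cost can be approximated within a polylogarithmic factor in polynomial time. The main tool is a recursively nested random walk, analyzed by a single entropy inequality.

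We also show that Worst-Case Connectivity with Uncertainty (WCU) has approximation threshold exactly 3.

## 1 Introduction

Devices with a common transmission range form a connected network exactly when that range covers the longest edge of their minimum spanning tree. Chambers et al. [5] asked what range is needed when each device is only confined to a region. The positions may be chosen by a designer or by an adversary.

Let $U_1,\dots,U_n$ be nonempty regions, with $n\ge2$. A *selection* is a tuple $P=(p_1,\dots,p_n)$ with $p_i\in U_i$. Its *bottleneck* is the length of the longest edge in a minimum spanning tree of $P$. This is twice the radius $\alpha$ used in [5], which does not affect approximation ratios.

**The BCU Problem.** Find a selection with the smallest bottleneck.

**The WCU Problem.** Find the largest bottleneck of any selection.

We consider two kinds of input. *Finite regions* are explicitly listed subsets of a metric space. *Geometric regions* lie in $\mathbb R^d$, for fixed $d$, and are finite unions of compact semialgebraic sets of constant description complexity. They include segments, disks and polygons, with any sizes and overlaps.

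In BCU every region must be reached, and every region supplies only one relay point. The following graph problem captures both requirements.

**The Min-Max Group Steiner Tree (MGS) Problem.** The input is an undirected graph $G=(V,E)$, a root $r$, a family of vertex sets called *groups*, and cost functions $c_1,\dots,c_k:E\to\mathbb Q_{\ge0}$. Find a tree $F$ that contains $r$, meets every group, and minimizes the *load* $\max_i c_i(F)$.

When all groups are singletons, this is the min-max, or robust, Steiner tree problem.

### 1.1 Related Work

Chambers et al. [5] proved that BCU is NP-hard for point pairs, vertical unit segments and unit squares, and that point pairs admit no ratio below $\sqrt5/2$ unless P = NP. They gave approximations for unit disks, including a factor 2 for WCU. They asked whether convex optimization could approximate BCU for segments or squares, and they left the complexity of WCU open. Cabello and Gajser [4] showed that BCU for points and segments is fixed-parameter tractable in the number of segments. For regions of at most two points in a metric space, Biniaz, Maheshwari and Smid [3] obtained a 3-approximation and a hardness factor of 2.

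For min-max problems, adding up the $k$ cost functions loses a factor $k$. Spanning trees admit a ratio of $O(\log k/\log\log k)$ [6], and Taziki and Vakilian [20] recently obtained $O(\log k)$ for connectivity augmentation. Optional vertices make these problems much harder. Even for a single path, the natural linear program has integrality gap $\Omega(\sqrt{|V|})$ [15]. Li, Xu and Zhang [17] gave a polylogarithmic ratio for paths, also in directed graphs, in *quasi-polynomial* time. Makarychev, Ovsiankin and Tani [18] gave quasi-polynomial algorithms for paths and group Steiner trees under $\ell_p$ objectives. Polynomial-time versions of these methods need bounded treewidth or similar structure [11, 17, 18]. We know of no earlier polynomial-time polylogarithmic approximation for min-max Steiner tree in general graphs.

We use Räcke's hierarchy [19, 2], the cut-matching game of Khandekar, Rao and Vazirani [16], and the rounding of Garg, Konjevod and Ravi [12], with a moment bound in the style of [11]. Using an LP solution as the capacities of a Räcke-type decomposition goes back at least to [8]. Czerner and Räcke [10] route inside a cluster by walking along the flows of a cut-matching game, which is essentially the base case of our recursion. Enlarging the state space of a walk to improve its mixing is the lifting idea of Chen, Lovász and Pak [7]. The new ingredients are the nested walk and its cost bound, Lemma 4.

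### 1.2 Our Main Results

1. BCU is hard to approximate within $\log^{2-\eta}n$ for finite regions in the plane, and within $o(\log\log n)$ for points and vertical unit segments. See Section 2.
2. MGS has a randomized polynomial-time $O(\log^{13}N)$-approximation, where $N$ counts vertices, edges, groups and cost functions. This is our main technical result. See Section 3.
3. BCU has a randomized polynomial-time $O(\log^{13}n)$-approximation for all geometric regions. The same holds for finite regions, with $n$ replaced by their total size. Min-max Steiner forest has an $O(\log^{15}N)$-approximation. See Section 4.
4. WCU has a 3-approximation for all finite or geometric regions. Every smaller ratio is NP-hard, even for points and point pairs in the plane. See Section 5.

## 2 Hardness Results for BCU

Both reductions use the fact that a selection with bottleneck $t$ needs about $\ell/t$ points to cross a gap of length $\ell$.

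### 2.1 BCU when the uncertainty regions are finite sets in the plane

**Theorem 1.** *For fixed $\eta>0$, BCU for finite regions in the plane has no polynomial-time $\log^{2-\eta}n$-approximation, unless $\mathrm{NP}\subseteq\mathrm{ZTIME}(n^{\mathrm{polylog}\,n})$.*

*Proof.* Halperin and Krauthgamer [13] proved this bound, in terms of the input size $K$, for group Steiner tree with one cost function on a tree. By standard rounding, at a constant loss, the costs $w_e$ are polynomially bounded integers. By adding edges of cost zero, the maximum degree is three.

Draw the tree without crossings along the lines of a grid, and enlarge the drawing by a sufficiently large polynomial factor. Let $X$ be the set of integer points on the drawing. In the middle of a straight piece of each edge $e$, call $2Kw_e$ consecutive points of $X$ *toll points*. For a budget $M$, create these regions:

- the root, and each group;
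- $|X|$ copies of the set of non-toll points of $X$;
- $2KM$ copies of $X$.

Given a group Steiner tree of cost at most $M$, occupy all its integer points and put the spare points at the root. The bottleneck is at most 1.

Conversely, take a selection with bottleneck at most an integer $t$, where $1\le t\le K$. Let $F$ be the subtree joining the root to the points selected for the groups. No edge of $F$ has $t$ consecutive unoccupied toll points, since the two sides of such a gap are more than $t$ apart. So each $e\in F$ holds at least $Kw_e/t$ selected toll points. At most $2KM$ toll points are selected, so $w(F)\le2tM$. Trying all $M$ turns a $t$-approximation for BCU into an $O(t)$-approximation for group Steiner tree. ∎

### 2.2 BCU when the uncertainty regions are points and vertical unit segments

**Theorem 2.** *BCU for points and vertical unit segments has no polynomial-time $o(\log\log n)$-approximation, unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log\log\log n)})$.*

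*Proof.* Chuzhoy and Naor [9] proved this bound for the following problem: each job has a list of time intervals, and one interval per job must be chosen to minimize the maximum overlap. Write the $m$ intervals as $[a_\ell,b_\ell)$ with integers $1\le a_\ell<b_\ell\le2m$. Number them so that the intervals of each job are consecutive.

Fix a budget $M\le m$. At every integer abscissa in $[2m,4m^2)$ place $M$ vertical segments. Let $s$ be their total number, put $\Delta=m(s+1)+1$, and let each segment span the heights $[0,m\Delta]$. They have unit length after scaling. The fixed points are the integer points of the following sets:

- the *spine* $\{4m^2+2m\}\times[0,m\Delta]$;
- for $0\le\ell\le m$, a *row* at height $\ell\Delta$ from $x=0$ to the spine, where for $\ell\ge1$ the *gap* $[2ma_\ell,2mb_\ell)$ is omitted;
- for each job, a *bar* on $x=0$ from its first row to its last.

The *comb* of a job is its bar together with the parts of its rows to the left of their gaps.

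Given a schedule with overlap at most $M$, fill the chosen gaps and put the spare points on row 0. The bottleneck is 1.

Conversely, suppose that the bottleneck is at most an integer $t\le m$. A comb is more than $m$ away from all other fixed points, so it must be joined to one of them by a chain of segment points with steps at most $t$. Segment points are more than $m$ away from the bars and the spine. By the choice of $\Delta$, no chain joins two different rows. Hence the chain crosses the gap of one of the job's rows, and we choose that interval. For the same reason, the chains of different jobs are disjoint.

For each unit time step $[\tau,\tau+1)$ in the chosen interval, the chain has at least $m/t$ points with abscissa in $[2m\tau,2m(\tau+1))$. There are only $2mM$ segments in this range, so the overlap is at most $2tM$. Trying all $M$ completes the reduction. ∎

## 3 An Approximation Algorithm for Min-Max Group Steiner Trees

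Let $N$ bound the total number of vertices, edges, groups and cost functions, and assume that $N$ exceeds a large constant. "With high probability" means with probability $1-N^{-c}$, for any desired constant $c$. We write $\delta(S)$ for the set of edges with exactly one end in $S$.

### Key Ideas

We solve a linear program whose constraints say that the cost spent inside a vertex set is bounded by the capacity entering it. We then decompose the solution into a hierarchy of well-connected clusters, select clusters at random, and join the selected clusters by walks.

The difficulty lies in the walks. Low congestion makes a random walk cheap on average for each cost function, yet every individual walk could be expensive for one of them. We need walks that are cheap for all $k$ functions at once.

Our walk follows a flow, but with small probability it takes a detour that randomizes its position within a cluster. Each detour is a walk of the same kind, with detours of its own. Induction on the nesting depth would lose a polylogarithmic factor at each level. We instead apply an entropy inequality to the whole nested walk, so that the levels contribute additively. This bounds the expected remaining cost from *every* state, which gives exponential tails and permits a union bound over the cost functions.

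### The Linear Program

Discard the groups that contain $r$, and assume that some group remains. The case $\mathrm{OPT}=0$ is a connectivity test. Otherwise, by trying polynomially many powers of two, scale the costs so that $1/2<\mathrm{OPT}\le1$. Delete every edge with some cost above 1.

For $x\in[0,1]^E$, put $\mu_i(v)=\sum_{e\in\delta(v)}c_i(e)x_e$. We require
$$
\begin{aligned}
x(\delta(S))&\ge1 &&\text{if $r\notin S$ and $S$ contains a group},\\
\mu_i(V)&\le2 &&\text{for all } i,\\
\mu_i(S)&\le2\,x(\delta(S)) &&\text{for all $i$, if } r\notin S.
\end{aligned}
$$
An optimal tree satisfies these constraints, because a tree that touches a set $S\not\ni r$ has an edge in $\delta(S)$. The first and third families can be separated by minimum cuts, so a feasible $x$ can be found in polynomial time. The third family resembles the capacity inequalities of vehicle routing and the subtree constraints of [17].

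**Lemma 1.** *Let $Q=16|E|$. In polynomial time one can find a connected multigraph $H$ on a set $W\ni r$, containing an even number, at most $Q$, of copies of each edge of $G$, and weights $\nu_i:W\to\mathbb Q_{\ge0}$, such that:*

1. *$c_i(\delta_H(v))\le\nu_i(v)$ for all $v$, and $\nu_i(W)\le2Q$;*
2. *$\nu_i(S)\le8|\delta_H(S)|$ for all $S\subseteq W\setminus\{r\}$;*
3. *for each group, $H$ has $3Q/4$ edge-disjoint paths from $r$ to that group.*

*Proof.* Put $z_e=2\lfloor Qx_e/2\rfloor$ and $\nu_i=Q\mu_i$. Let $H$ have $z_e$ copies of each edge $e$. While some $S$ and $i$ violate (2), delete the vertices of $S$. Now (1) and (2) hold.

Let $S_1,S_2,\dots$ be the deleted sets and $W$ the remainder. Let $E'$ be the set of edges of $G$ between different parts of this partition. The deletion rule and the third family of constraints give
$$8z(E')\le2Q\sum_jx(\delta_G(S_j))\le4Q\,x(E')\le4z(E')+8|E|,$$
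so $z(E')\le2|E|$.

Suppose that $S\subseteq W\setminus\{r\}$ contains all surviving vertices of a group. The first constraint for $S\cup(V\setminus W)$ gives $Q\le|\delta_H(S)|+z(E')+2|E|$. Thus $|\delta_H(S)|\ge3Q/4$, and Menger's theorem gives (3). Finally, keep only the component of $r$. ∎

From now on we work in $H$, which has at most $16N^2$ edges.

### Clusters and Ports

A *hierarchy* is a laminar family of subsets of $W$, called *clusters*, that contains $W$ and all singletons. It forms a tree, and $C^+$ denotes the parent of $C$. Let $\partial C$ be the set of pairs $(e,v)$ with $e\in\delta(C)$ and $v$ the end of $e$ in $C$. Such a pair is a *port located at* $v$.

For a non-leaf cluster $S$, let $P_S$ be the union of the sets $\partial C$ over its children $C$. For a leaf, let $P_S=\partial S$. In both cases $\partial S\subseteq P_S$, and $N_S=|P_S|$ is even.

We use the following theorem of Bienkowski, Korzeniowski and Räcke [2], which is the polynomial-time form of [19].

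> *In time polynomial in the size of $H$, one can find a hierarchy of height $O(\log N)$ with the following property. For every non-leaf cluster $S$, a demand of $1/N_S$ between each ordered pair of ports in $P_S$ can be routed fractionally inside $H[S]$ with congestion $O(\log^3N)$.*

Fix this hierarchy and an integer $h=\Theta(\log N)$ such that every vertex lies in at most $h$ clusters. Let $(A,A')$ be a partition of $P_S$ into equal halves. Keeping the demands in $A\times A'$ and doubling them gives a flow in $H[S]$ with one unit of supply at each port of $A$ and one unit of demand at each port of $A'$. Its congestion is at most an integer $\gamma=O(\log^3N)$. A maximum-flow computation finds an integral acyclic flow with these properties, which we call an *$(A,A')$-flow*.

Let $S^*$ be the smallest cluster that contains $r$ and has $|\partial S^*|\le Q/4$. It exists because $W$ qualifies, and it is not a leaf by Lemma 1(3). We discard all clusters not contained in $S^*$. Then
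$$\nu_i(C)\le8|\partial C|\quad\text{for }C\ne S^*,\qquad\qquad\nu_i(C)\le8N_C\quad\text{for all }C.\tag{1}$$
Indeed, if $r\notin C$, the first bound is Lemma 1(2). If $r\in C\ne S^*$, it follows from $|\partial C|>Q/4$ and $\nu_i(W)\le2Q$. The second bound follows from the first, by summing over the children when $C$ is not a leaf.

### Circuits

A *circuit* is a finite directed multigraph with positive arc weights $w$, and nonnegative *entry* and *exit* weights $a$ and $b$ on its nodes. We require that every node $y$ satisfies
$$d(y):=a(y)+w(\text{arcs into }y)=b(y)+w(\text{arcs out of }y)>0,$$
and that every node can reach a node with $b>0$. At $y$, the *walk* follows an outgoing arc of weight $w$ with probability $w/d(y)$, and exits with probability $b(y)/d(y)$.

Start the walk from a nonnegative measure $\sigma$ on the nodes, with expectations extended linearly in $\sigma$. The *density* $\psi(y)$ of $\sigma$ is the expected number of visits to $y$, divided by $d(y)$. It is the unique solution of
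$$d(z)\psi(z)=\sigma(z)+\sum_{y\to z}w(y,z)\,\psi(y).\tag{2}$$
An arc $y\to z$ is traversed $w(y,z)\psi(y)$ times in expectation. The density of $\sigma=a$ is identically 1. Write $|a|$ for the total entry weight.

The next lemma is a form of the standard entropy-dissipation estimate for Markov chains.

**Lemma 2.** *If $\sigma$ has total mass 2 and $\sigma\ge a/|a|$, then*
$$\sum_{y\to z}w(y,z)\Big(\sqrt{\psi(y)}-\sqrt{\psi(z)}\Big)^2\le2+2\ln\big(|a|\max\psi\big).$$
*If the circuit has $m$ nodes and all positive arc and exit weights are at least $w_0$, then $\max\psi\le2m/w_0$.*

*Proof.* We have $\psi\ge1/|a|$, and summing (2) gives $\sum b\psi=2$. The inequality $\ln\xi\le\xi-1$ at $\xi=\sqrt{t/s}$ gives
$$(\sqrt s-\sqrt t)^2\le s\ln(s/t)+(t-s).$$
We sum the two terms on the right over all arcs. By (2),
$$\sum_{y\to z}w\,\psi(y)\ln\frac{\psi(y)}{\psi(z)}=\sum(d-b)\psi\ln\psi-\sum(d\psi-\sigma)\ln\psi=\sum\sigma\ln\psi-\sum b\psi\ln\psi.$$
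This is at most $2\ln(\max\psi/\min\psi)$. Also, $\sum_{y\to z}w\,(\psi(z)-\psi(y))=\sum(b-a)\psi\le2$. This proves the first claim.

For the second claim, let $\theta$ be a value of $\psi$, and let $\theta'$ be the next smaller value, or 0 if there is none. Let $o$ be the total weight of the arcs and exits leaving the set $\{\psi\ge\theta\}$. Then $o\ge w_0$, and the arcs entering this set have total weight at most $o$. Summing (2) over the set gives $o\theta\le2+o\theta'$. So each of the at most $m$ differences $\theta-\theta'$ is at most $2/w_0$. ∎

### Mixers

Let $T=\Theta(\log^2N)$ be an integer with a sufficiently large constant, and put
$$\varepsilon=\frac1{64Th^2}.$$
Let $D$ be the least integer with $h^D\ge16T\gamma|E(H)|^2$. Then $D=O(\log N/\log\log N)$.

For each non-leaf cluster $S$ and each *order* $\ell=0,\dots,D$, we define a circuit $\mathcal M_\ell(S)$, called a *mixer*. It has nodes $(t,p)$ for $0\le t\le T$ and $p\in P_S$. Each node $(0,p)$ has entry weight 1, and each node $(T,p)$ has exit weight 1.

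*Stage* $t$ joins layer $t-1$ to layer $t$. It is specified by a partition $(A,A')$ of $P_S$ into equal halves. It contains an arc $(t-1,p)\to(t,p)$ of weight $1/2$ for every $p$, a *sheet* for $(A,A')$, and a sheet for $(A',A)$. The sheet for $(A,A')$ is a fresh copy of the vertex set $S$, with the following attachments.

- For each $p\in A$, an arc of weight $1/2$ leads from $(t-1,p)$ to the location of $p$. For each $q\in A'$, an arc of weight $1/2$ leads from the location of $q$ to $(t,q)$.
- Each edge that carries $f>0$ units of an $(A,A')$-flow gives a *flow arc* of weight $f/2$ in the direction of the flow.
- If $\ell\ge1$, then for every non-leaf cluster $C\subseteq S$, including $S$ itself, we attach a fresh copy of $\mathcal M_{\ell-1}(C)$ with all weights multiplied by $\varepsilon$. Its entry and exit at each port $p$ are replaced by arcs of weight $\varepsilon$ from and to the location of $p$ in the sheet.

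Isolated nodes are deleted. The weights balance at every node.

Every node has a location in $H$, and only flow arcs change the location. A walk in $\mathcal M_\ell(S)$ therefore traces a walk in $H[S]$, and each flow arc has the costs of its edge. The mixer's own $2T$ sheets have *depth* 0. The sheets of a mixer attached to a sheet of depth $j$ have depth $j+1$. Thus weights at depth $j$ carry a factor $\varepsilon^j$.

Let $K(p,q)$ be the probability that the walk from $(0,p)$ exits at $(T,q)$. This matrix is doubly stochastic, because the density of $a$ is 1.

**Lemma 3.** *All mixers can be constructed in expected polynomial time so that:*

1. *$K(p,q)\ge1/(2N_S)$ for all $p,q\in P_S$;*
2. *each mixer has $N^{O(1)}$ nodes, and all its positive weights are at least $N^{-O(1)}$;*
3. *the flow arcs of depth $j$ over any one edge of $H$ have total weight at most $T\gamma h^{-j}$.*

*Proof.* At most $2T(2Th)^j$ sheets of depth $j$ contain a given vertex. A flow arc of such a sheet has weight at most $\varepsilon^j\gamma/2$, which gives (3). Both $(2Th)^D$ and $\varepsilon^{-D}$ are $h^{O(D)}=N^{O(1)}$, and all weights are multiples of $\varepsilon^D/2$. This gives (2).

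We build the mixers by increasing order. First we check that every node can reach an exit. In a sheet of order 0 this follows from acyclicity. At higher order, (1) for the attached mixers makes the locations of each $P_C$ mutually reachable. Since $\emptyset\ne\partial C\subseteq P_C\cap P_{C^+}$ for $C\subsetneq S$, all vertices of the sheet are mutually reachable, and so all reach its outgoing arcs.

To obtain (1), we choose the stages by the cut-matching argument of [16]. Let $K_t$ be the matrix of the first $t$ stages, computed exactly by solving a linear system. Let $\pi_q$ be column $q$ of $K_t$ with $1/N_S$ subtracted from each entry. Put $\Phi=\sum_q\|\pi_q\|^2$. Then $\sum_q\pi_q=0$, and initially $\Phi<N_S$.

Draw a uniformly random sign vector $g$ and put $\zeta_q=\langle g,\pi_q\rangle$. The sum $\sum_q\zeta_q^2$ has mean $\Phi$ and second moment at most $3\Phi^2$. By the Paley–Zygmund and Hoeffding inequalities, with constant probability
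$$\sum_q\zeta_q^2\ge\Phi/2\qquad\text{and}\qquad(\zeta_p-\zeta_q)^2\le O(\log N)\,\|\pi_p-\pi_q\|^2\quad\text{for all }p,q.$$
Redraw until both hold. Split the ports into halves $A$ and $A'$ at a median $\theta$ of the values $\zeta_q$.

The new stage has matrix $(I+M)/2$, where $M$ is doubly stochastic and supported on pairs of ports in opposite halves. It replaces $\pi_q$ by $\sum_pM(p,q)(\pi_p+\pi_q)/2$. By convexity, $\Phi$ drops by at least $\frac14\sum_{p,q}M(p,q)\|\pi_p-\pi_q\|^2$. Whatever $M$ is,
$$\sum_{p,q}M(p,q)(\zeta_p-\zeta_q)^2\ge2\sum_q(\zeta_q-\theta)^2\ge2\sum_q\zeta_q^2\ge\Phi.$$
So each stage multiplies $\Phi$ by at most $1-\Omega(1/\log N)$. After $T$ stages, $\Phi\le1/(4N_S^2)$, which gives (1). ∎

### Light Walks

The following lemma is the core of the algorithm.

**Lemma 4.** *Fix a cost function $c_i$ and any starting node of a mixer $\mathcal M_D(S)$. The expected $c_i$-cost that the walk incurs on flow arcs of depth less than $D$ is $O(\log^{10}N)$.*

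*Proof.* Write $\nu=\nu_i$. Let $\sigma$ be the unit mass at the starting node plus $a/|a|$, and let $\psi$ be its density. The added mass can only increase the expected cost. Put $u=\sqrt\psi$.

Let $X$ be a sheet of depth less than $D$, with cluster $S_X$. Write $u_X(v)$ for the value of $u$ at its copy of $v$, and $u_X(p)$ for the value at the location of a port $p$. For each cluster $C\subseteq S_X$, define
$$m_X(C)=\frac1{N_C}\sum_{p\in P_C}u_X(p),\qquad V_X(C)=\sum_{p\in P_C}\big(u_X(p)-m_X(C)\big)^2.$$
For a leaf $C=\{v\}$, we have $m_X(C)=u_X(v)$ and $V_X(C)=0$. Define the *variation* and the *baseline* of $X$ by
$$V_X=\sum_{C\subseteq S_X}V_X(C),\qquad\beta_X=\nu(S_X)\,m_X(S_X)^2.$$
For $j<D$, let $V_j$ and $\beta_j$ be the sums of $\varepsilon^jV_X$ and of $\varepsilon^j\beta_X$ over all sheets of depth $j$.

*Step 1: the variation is small at every depth.* Fix $j<D$. Remove every mixer attached to a sheet of depth $j$, together with everything nested in it. If the removed mixer has cluster $C$ and matrix $K$, then for all $p,q\in P_C$ insert an arc of weight $\varepsilon^{j+1}K(p,q)$ from the location of $p$ to the location of $q$ in that sheet. Move the mass of $\sigma$ inside the mixer to the nodes where its walk first emerges.

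Since $K$ is doubly stochastic, the result is a circuit with the same values $d(y)$. Its walk is the original walk, observed only at the remaining nodes. Hence its density is the restriction of $\psi$.

By Lemmas 2 and 3(2), applied to the original circuit, $\max\psi\le N^{O(1)}$. Now apply the first part of Lemma 2 to the new circuit. By Lemma 3(1), the arcs inserted for a sheet $X$ and a cluster $C$ contribute at least
$$\frac{\varepsilon^{j+1}}{2N_C}\sum_{p,q\in P_C}\big(u_X(p)-u_X(q)\big)^2=\varepsilon^{j+1}V_X(C).$$
Therefore
$$V_j=O(\varepsilon^{-1}\log N)\qquad\text{for every }j<D.\tag{3}$$

*Step 2: variation and baseline control the cost in a sheet.* We claim that every family $\mathcal F$ of disjoint clusters inside $S_X$ satisfies
$$\sum_{C\in\mathcal F}\nu(C)\,m_X(C)^2\le2\beta_X+64hV_X.\tag{4}$$
For $C\subsetneq S_X$, put $\Delta_C=m_X(C)-m_X(C^+)$. Then
$$|\partial C|\,\Delta_C^2\le2\sum_{p\in\partial C}\big(u_X(p)-m_X(C)\big)^2+2\sum_{p\in\partial C}\big(u_X(p)-m_X(C^+)\big)^2.$$
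Here $\partial C\subseteq P_C$, and the boundaries of the children of $C^+$ partition $P_{C^+}$. Summing over $C$ gives $\sum_C|\partial C|\Delta_C^2\le4V_X$. By (1), $\sum_C\nu(C)\Delta_C^2\le32V_X$.

The Cauchy–Schwarz inequality along the ancestors of $C$ gives
$$m_X(C)^2\le2m_X(S_X)^2+2h\sum_{C\subseteq C'\subsetneq S_X}\Delta_{C'}^2.$$
Multiply by $\nu(C)$ and sum over $\mathcal F$. The members of $\mathcal F$ inside $C'$ have total weight at most $\nu(C')$, which proves (4).

*Step 3: the baselines do not grow with the depth.* Let $X$ be a sheet of depth $j<D$ for a partition $(A,A')$. Let $\mathcal M$ be the mixer copy of which it is one of the $2T$ sheets, and put $C=S_X$. Let $\tau$ be the expected number of passages through $\mathcal M$, including a passage that starts inside it.

Each passage moves from $X$ to the next layer of $\mathcal M$ at most once. The arcs for this move have weight $\varepsilon^j/2$, so $\varepsilon^j\sum_{q\in A'}u_X(q)^2\le2\tau$. Moreover,
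$$\tfrac12N_C\,m_X(C)^2\le2\sum_{q\in A'}u_X(q)^2+2V_X.$$
Using $\nu(C)\le8N_C$, we obtain
$$\varepsilon^j\beta_X\le8\,\frac{\nu(C)}{N_C}\,\tau+32\,\varepsilon^jV_X.$$

If $j=0$, then $\tau=2$, and so $\beta_0\le256T+32V_0$.

If $j\ge1$, let $Y$ be the sheet to which $\mathcal M$ is attached. Then
$$\tau=\sigma(\mathcal M)+\varepsilon^j\sum_{p\in P_C}u_Y(p)^2=\sigma(\mathcal M)+\varepsilon^j\big(N_C\,m_Y(C)^2+V_Y(C)\big),$$
and hence
$$\varepsilon^j\beta_X\le64\,\sigma(\mathcal M)+\varepsilon^j\big(8\nu(C)\,m_Y(C)^2+64V_Y(C)+32V_X\big).$$
Sum this over all sheets of depth $j$. Their mixers are disjoint and have $2T$ sheets each. The clusters inside $S_Y$ split into at most $h$ disjoint families, and (4) applies to each family. Thus
$$
\begin{aligned}
\beta_j&\le256T+2T\varepsilon\big(8h(2\beta_{j-1}+64hV_{j-1})+64V_{j-1}\big)+32V_j\\
&\le256T+\tfrac12\beta_{j-1}+18V_{j-1}+32V_j.
\end{aligned}
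$$
Together with (3), this gives $\beta_j=O(\varepsilon^{-1}\log N)$ for every $j<D$.

*Step 4: summing the costs.* By Lemma 1(1), the expected cost incurred on the flow arcs of a sheet $X$ of depth $j$ is at most $\frac\gamma2\varepsilon^j\sum_v\nu(v)u_X(v)^2$. Apply (4) to the family of leaves. The total is at most
$$\frac\gamma2\sum_{j<D}(2\beta_j+64hV_j)=O(\gamma Dh\,\varepsilon^{-1}\log N)=O(\log^{10}N).\qquad∎$$

**Lemma 5.** *There is an $L=O(\log^{11}N)$ with the following property. For every non-leaf cluster $S$ and all $p,q\in P_S$, one can sample in expected polynomial time a walk $\omega_{pq}$ in $H[S]$ from the location of $p$ to the location of $q$, such that for all $i$:*

1. *$c_i(\omega_{pq})\le L$ always holds;*
2. *$\frac1{N_S}\sum_{p,q\in P_S}\mathbb E\,c_i(\omega_{pq})\le4T\gamma\,\nu_i(S)$.*

*Proof.* Let $\Lambda$ be the bound of Lemma 4, and run the walk of $\mathcal M_D(S)$ from $(0,p)$. Count only the $c_i$-cost incurred at depth less than $D$. Make a mark whenever the cost since the previous mark exceeds $2\Lambda$. Each arc costs at most 1, so a section between marks costs at most $2\Lambda+1$. By Markov's inequality and the strong Markov property, there are $s$ or more marks with probability at most $2^{-s}$. Choose $s=O(\log N)$ with $k2^{-s}\le1/(16|E(H)|)$, and put $L=s(2\Lambda+1)$. Note that $1/(16|E(H)|)\le1/(8N_S)$.

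The unit mass at $(0,p)$ is at most $a$, so its density is at most 1. By Lemma 3(3) and the choice of $D$, the walk uses a flow arc of depth $D$ with probability at most $|E(H)|T\gamma h^{-D}\le1/(8N_S)$.

Call a walk *light* if all its $k$ costs are at most $L$. We have shown that the walk fails to be light with probability at most $1/(4N_S)$. By Lemma 3(1), it is light and exits at $q$ with probability at least $1/(4N_S)$. Let $\omega_{pq}$ be the walk conditioned on this event, sampled by rejection.

For (2), the conditioning increases probabilities by a factor of at most $4N_S$. So the left side of (2) is at most four times the expected cost of the walk started from $a$. That walk has density 1. By Lemma 3(3), it uses each edge of $H[S]$ at most $2T\gamma$ times in expectation. These edges have total cost at most $\nu_i(S)/2$. ∎

### Description of the Algorithm

Put $y_{S^*}=1$ and $y_C=\min\{y_{C^+},\,4|\partial C|/Q\}$ for $C\ne S^*$. Every cluster containing $r$ has $y_C=1$. By (1) and induction from $S^*$ downward,
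$$\nu_i(C)\le2Q\,y_C.\tag{5}$$

One *round* consists of three steps.

1. Select $S^*$. Going downward, select each child $C$ of a selected cluster independently with probability $y_C/y_{C^+}$.
2. For each selected $C\ne S^*$, draw a uniformly random port $p_C\in\partial C$.
3. For each selected non-leaf $S$, list the ports $p_C$ of its selected children in a fixed order, and append $p_S$ if $S\ne S^*$. For every two consecutive ports $p,p'$ of the list, draw a fresh uniformly random $q\in P_S$, and buy fresh walks $\omega_{pq}$ and $\omega_{p'q}$ of the cluster $S$.

The algorithm runs $O(h\log N)$ independent rounds and returns a spanning tree of the edges bought. The walks of one round connect all its selected leaves, and $\{r\}$ is always selected.

**Lemma 6.** *With high probability, the tree meets every group.*

*Proof.* Fix a group. At least $Q/2$ of the paths in Lemma 1(3) avoid $\delta(S^*)$. Take $Q/2$ of them, and let $\xi(v)$ be the fraction that end at $v$. If $r\notin C$, then $\xi(C)\le2|\partial C|/Q$. By induction, $\xi(C)\le y_C$ for all $C$.

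Let $Z$ be the sum of $\xi(v)/y_{\{v\}}$ over the leaves selected in one round. Then $\mathbb EZ=1$. Grouping pairs of leaves by their lowest common ancestor gives
$$\mathbb EZ^2\le\sum_C\frac{\xi(C)^2}{y_C}\le\sum_C\xi(C)\le h.$$
So $\Pr[Z>0]\ge1/h$. The claim follows from the number of rounds and a union bound. ∎

**Lemma 7.** *With high probability, the tree has load $O(\log^{13}N)$.*

*Proof.* Fix $i$. For $p\in P_S$, let $e_S(p)$ be the expected $c_i$-cost of $\omega_{pq}$ for uniformly random $q\in P_S$. Put $e_S=0$ for leaves. Define $\kappa_{S^*}=0$ and
$$\kappa_C=\frac2{|\partial C|}\sum_{p\in\partial C}\big(e_{C^+}(p)+e_C(p)\big)\le4L.$$
The port $p_C$ starts at most two walks of $C^+$ and at most two walks of $C$. Let $Y_S$ be the sum of $\kappa_C$ over the selected clusters $C\subseteq S$. Given the outcome of step 1, the expected cost of the round is then at most $Y_{S^*}$.

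By Lemma 5(2) and (5), every cluster $S$ satisfies
$$\sum_{C\subsetneq S}y_C\kappa_C\le\frac{16}Q\sum_{C\subseteq S}\ \sum_{p\in P_C}e_C(p)\le\frac{64T\gamma h}Q\,\nu_i(S)\le128T\gamma h\,y_S.$$
Hence $\bar Y_S:=\mathbb E[Y_S\mid S\text{ selected}]$ is at most $J:=4L+128T\gamma h=O(\log^{11}N)$.

Put $\theta=1/(3hJ)$. We claim that a cluster $S$ of height $\ell$ satisfies
$$\mathbb E\big[e^{\theta Y_S}\mid S\text{ selected}\big]\le\exp\big(\theta(1+1/h)^\ell\,\bar Y_S\big).$$
For a leaf this is an equality. For a child $C$ of $S$, put $t_C=\theta(1+1/h)^{\ell-1}\bar Y_C$. Then $t_C\le1/h$, so $e^{t_C}-1\le(1+1/h)t_C$. By independence and induction, the left side is at most
$$e^{\theta\kappa_S}\prod_C\Big(1+\frac{y_C}{y_S}\big(e^{t_C}-1\big)\Big)\le\exp\Big(\theta\kappa_S+(1+1/h)\sum_C\frac{y_C}{y_S}\,t_C\Big).$$
This proves the claim.

In particular, $\mathbb E\,e^{\theta Y_{S^*}}\le e^{1/h}$. By Markov's inequality, the sum of $Y_{S^*}$ over all $O(h\log N)$ rounds is $O(\theta^{-1}\log N)=O(\log^{13}N)$ with high probability.

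Now condition on step 1 of all rounds. Each walk shares a random port with at most four other walks. So the walks split into five classes, each consisting of mutually independent walks with costs in $[0,L]$. By the Chernoff bound, their total cost is, with high probability, at most twice its conditional expectation plus $O(L\log N)$. A union bound over $i$ completes the proof. ∎

Every step takes expected polynomial time, so we have proved the following.

**Theorem 3.** *There is a randomized polynomial-time algorithm that, for any undirected graph and any number of cost functions, returns with high probability an $O(\log^{13}N)$-approximate solution to MGS.*

## 4 Polylogarithmic Approximations for BCU and Steiner Forests

To solve BCU, we find a tree that uses each region only a few times and then thin it out with Hall's theorem. A similar use of distinct representatives appears in [3].

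**Theorem 4.** *BCU has a randomized polynomial-time approximation with ratio $O(\log^{13}\sum_i|U_i|)$ for finite regions, and with ratio $O(\log^{13}n)$ for geometric regions.*

*Proof.* *Finite regions.* Guess the optimal bottleneck $\lambda$ among the pairwise distances. Build a graph with a vertex $(i,p)$ of *color* $i$ for each $p\in U_i$. Join two vertices if their points are within distance $3\lambda$. The groups are the color classes, and $c_i(e)$ is the number of ends of $e$ with color $i$. Try each vertex of color 1 as the root.

The cube of a connected graph has a Hamiltonian path [14]. So an optimal selection gives a path of load at most 2 that meets all groups. Theorem 3 therefore returns a tree $F$ in which every color occurs at least once and at most $B$ times, where $B=O(\log^{13}\sum_i|U_i|)$.

Take a maximal set of vertices of $F$ that are pairwise more than $2B$ edges apart. If it has one element, then $F$ has diameter at most $4B$, and we choose any vertex of each color. Otherwise, the balls of radius $B$ around its elements are disjoint and have at least $B$ vertices each. Any $t$ of these balls thus contain at least $t$ colors. By Hall's theorem, we can choose one vertex in each ball so that their colors are distinct. For each remaining color, choose any vertex of $F$ with that color.

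Every vertex of $F$ is now within $3B$ edges of a chosen vertex. So the chosen vertices are connected by steps of at most $6B+1$ edges. In both cases the bottleneck is at most $3(6B+1)\lambda$.

*Geometric regions.* We use the fact that, in fixed dimension, quantifier elimination and sampling a point from each cell of a semialgebraic arrangement take polynomial time [1].

Compute the radius $\rho$ of a smallest ball that meets all regions. If $\rho=0$, select its center in every region. Otherwise $\rho/n\le\mathrm{OPT}\le2\rho$. Choose a rational $\eta\in[\rho/(2n),\rho/n]$, and let $Z=\eta\mathbb Z^d\cap[-4n^2\eta,4n^2\eta]^d$. For $t\in\mathbb R^d$, put
$$U_i(t)=\{z\in Z:\operatorname{dist}(t+z,U_i)\le d\eta\}.$$
The conditions $z\in U_i(t)$ define an arrangement of polynomial size in the space of translations $t$. Take one $t$ from each cell. Whenever all $U_i(t)$ are nonempty, solve this finite instance, which has size $n^{O(d)}$.

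A solution of any such instance gives a selection of the original regions, with bottleneck larger by at most $2d\eta$. If $t$ is a point of an optimal selection, then all its points lie within $2n\rho\le4n^2\eta$ of $t$. The finite instance of that cell therefore has optimum at most $\mathrm{OPT}+2d\eta$. Since $\eta\le\mathrm{OPT}$, the best selection found has the stated ratio. ∎

In the *min-max Steiner forest* problem, the root and groups are replaced by pairs of vertices. We seek an edge set of minimum load that connects each pair.

**Theorem 5.** *Min-max Steiner forest has a randomized polynomial-time $O(\log^{15}N)$-approximation.*

*Proof.* We work in phases, contracting the edges bought so far. Call a component *active* if it contains exactly one vertex of some pair. Suppose that there are $s$ active components. An optimal forest joins each of them to another one. So there are at least $s/3$ disjoint couples of active components, each joined by the optimal forest.

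Let $q=\lfloor s/(c\ln N)\rfloor$ for a large constant $c$. If $q=0$, take one active component as the only group and merge the others into a root. If $q\ge1$, merge each active component into the root with probability $1/2$, and otherwise assign it to one of $q$ groups uniformly at random. A given couple joins a given group to the root with probability $1/(2q)$. So, with high probability, the resulting MGS instance has optimum at most $\mathrm{OPT}$.

Buy the tree of Theorem 3. It joins at least $\max\{q,1\}$ active components to components in the root, so $s$ drops by at least this number. After $O(\log^2N)$ phases no component is active. Each phase adds load $O(\log^{13}N)\cdot\mathrm{OPT}$. ∎

## 5 The WCU Problem

The worst case is governed by two simple strategies of the adversary: isolating one point, and using a gap in the union of all regions.

**Theorem 6.** *For finite or geometric regions, one can compute in polynomial time a value between the WCU optimum and three times that optimum.*

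*Proof.* Let $X=\bigcup_iU_i$. Let $\Gamma$ be the infimum of the values $\lambda$ for which any two points of $X$ are joined by a chain in $X$ with steps at most $\lambda$. Put
$$I=\max_i\ \max_{x\in U_i}\ \min_{j\ne i}\ \max_{y\in U_j}\operatorname{dist}(x,y).$$
We output $\Gamma+2I$. The value $\Gamma$ comes from a minimum spanning tree on the connected components of $X$. The value $I$ is found by enumeration for finite regions, and by quantifier elimination in a fixed number of variables for geometric regions [1].

Selecting the maximizing $x$, and the point farthest from $x$ in every other region, shows that $I\le\mathrm{OPT}$. For $\lambda<\Gamma$, the set $X$ splits into two nonempty parts with all distances between them above $\lambda$. Since $n\ge2$, some selection meets both parts. Hence $\Gamma\le\mathrm{OPT}$, and the output is at most $3\,\mathrm{OPT}$.

Conversely, fix any selection. Every point of $X$ is within $I$ of a selected point. Join two selected points by a chain in $X$ with steps at most $\lambda>\Gamma$, and replace each point of the chain by a nearest selected point. The new steps are at most $\lambda+2I$. Thus $\mathrm{OPT}\le\Gamma+2I$. ∎

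**Theorem 7.** *It is NP-hard to approximate WCU within any factor less than 3, even for points and point pairs in the plane.*

*Proof.* We reduce from 3-SAT with $m$ clauses. The fixed points are the integer points of the two *bars* $\{0,9\}\times[0,4m]$, and the points $(3,4j)$ and $(6,4j)$ for $1\le j\le m$. In the row at height $4j$, the abscissas $\{1,2\}$, $\{4,5\}$ and $\{7,8\}$ form three *gates*, one for each literal of clause $j$.

Two gates *conflict* if they lie in the same row or have complementary literals. For each point $p$ of a gate and each point $q$ of a conflicting gate, add the region $\{p,q\}$.

Suppose that the formula is satisfiable. In each row, pick the gate of a true literal. No two of these gates conflict, so some selection leaves them all empty. The selected points to the left of the empty gates are at distance at least 3 from those to the right. Hence $\mathrm{OPT}\ge3$.

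Suppose that the formula is unsatisfiable, and take any selection. Call a gate *open* if at least one of its points is not selected. Two conflicting gates cannot both be open. Each row therefore has at most one open gate, so every selected point is joined to a bar by unit steps. If every row had an open gate, these gates would give a satisfying assignment. So some row is full, and it joins the two bars. Hence $\mathrm{OPT}=1$. ∎

## 6 Conclusions

For arbitrary regions, the best achievable ratio for BCU is polylogarithmic, while for WCU it is exactly 3. In this sense the best case is the harder of the two problems.

Several questions remain. The exponent for BCU lies between 2 and 13. We have not tried to optimize it, nor the large degree of the polynomial running time. Our hardness proofs do not apply to disks, so a constant factor for BCU with overlapping disks is still possible, and the complexity of WCU for convex regions is open. Finally, mixers send flow in both directions along an edge, so Theorem 3 does not extend to directed graphs by this method.

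## References

1. S. Basu, R. Pollack, M.-F. Roy. *Algorithms in Real Algebraic Geometry*, 2nd ed. Springer, 2006.
2. M. Bienkowski, M. Korzeniowski, H. Räcke. A practical algorithm for constructing oblivious routing schemes. SPAA 2003.
3. A. Biniaz, A. Maheshwari, M. Smid. Approximating bottleneck spanning trees on partitioned tuples of points. arXiv:2111.05780.
4. S. Cabello, D. Gajser. Connectivity with uncertainty regions given as line segments. arXiv:2303.10028.
5. E. Chambers, A. Erickson, S. P. Fekete, J. Lenchner, J. Sember, V. Srinivasan, U. Stege, S. Stolpner, C. Weibel, S. Whitesides. Connectivity graphs of uncertainty regions. *Algorithmica*, 2017. arXiv:1009.3469.
6. C. Chekuri, J. Vondrák, R. Zenklusen. Dependent randomized rounding via exchange properties of combinatorial structures. FOCS 2010.
7. F. Chen, L. Lovász, I. Pak. Lifting Markov chains to speed up mixing. STOC 1999.
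8. Q. Chen, B. Laekhanukit, C. Liao, Y. Zhang. Survivable network design revisited: group-connectivity. FOCS 2022.
9. J. Chuzhoy, J. Naor. New hardness results for congestion minimization and machine scheduling. *J. ACM* 53, 2006.
10. P. Czerner, H. Räcke. Compact oblivious routing in weighted graphs. arXiv:2007.02427.
11. M. Dinitz, G. Kortsarz, S. Li. Degrees and network design: new problems and approximations. arXiv:2302.11475.
12. N. Garg, G. Konjevod, R. Ravi. A polylogarithmic approximation algorithm for the group Steiner tree problem. *J. Algorithms* 37, 2000.
13. E. Halperin, R. Krauthgamer. Polylogarithmic inapproximability. STOC 2003.
14. J. J. Karaganis. On the cube of a graph. *Canad. Math. Bull.* 11, 1968.
15. A. Kasperski, P. Zieliński. Approximating some network problems with scenarios. arXiv:1806.08936.
16. R. Khandekar, S. Rao, U. Vazirani. Graph partitioning using single commodity flows. *J. ACM* 56, 2009.
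17. S. Li, C. Xu, R. Zhang. Polylogarithmic approximation for robust s-t path. arXiv:2305.16439.
18. Y. Makarychev, M. Ovsiankin, E. Tani. Approximation algorithms for $\ell_p$-shortest path and $\ell_p$-network design problems. ICALP 2024.
19. H. Räcke. Minimizing congestion in general networks. FOCS 2002.
20. M. Taziki, A. Vakilian. Approximation algorithms for multi-criteria network design problems. arXiv:2611.04742.
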